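\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\sA}{{\mathcal A}}
\newcommand{\sE}{{\mathcal E}}
\newcommand{\sG}{{\mathcal G}}
\newcommand{\sK}{{\mathcal K}}
\newcommand{\sM}{{\mathcal M}}
\newcommand{\sN}{{\mathcal N}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sP}{{\mathcal P}}
\newcommand{\sX}{{\mathcal X}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\ee}{{\mathbf e}}
\newcommand{\fh}{{\mathfrak h}}
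\newcommand{\fsp}{{\mathfrak{sp}}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\proofend}{\hfill$\square$\medskip}

\title[Subvarieties of General Type in Siegel Modular Varieties]
{Conormal Quadrics and Subvarieties of General Type in Siegel Modular
Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every irreducible divisor in the moduli space $\sA_g$ of
principally polarized abelian varieties is of general type when
$g\geq 7$. This property was conjectured by E. Freitag for large $g$
and was known for $g\geq 10$. It follows that $\sA_g$ has no nontrivial
birational automorphism for $g\geq 7$. For $g\geq 9$ we show that the
least codimension of a subvariety of $\sA_g$ which is not of general
type is exactly $g-1$. The proofs rest on a bound for the rank strata
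in the conormal space of a Hodge generic subvariety.
\end{abstract}

\maketitle

\section{Introduction}

Let $\sA_g=Sp_{2g}(\Z)\backslash\HH_g$ be the coarse moduli space of
complex principally polarized abelian varieties of dimension $g$. By
the work of Y.-S. Tai \cite{Ta}, E. Freitag \cite{F1} and D. Mumford
\cite{Mu}, it is of general type for $g\geq 7$. Freitag \cite{F2} raised
the same question for its subvarieties. He conjectured that for large
$g$ all divisors of $\sA_g$ are of general type, a property which
allows one to recover $\sA_g$ from its function field. By the work of
R. Weissauer \cite{W} and S. Tsuyumine \cite{Ts}, the conjecture holds
for $g\geq 10$, and Weissauer treated subvarieties of codimension up to
$g-13$. Criteria based on curvature, and results with level structure,
were given by Y. Brunebarbe \cite{Br} and B. Cadorel \cite{Ca}.

Two problems remain from this work. The first is whether Freitag's
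property holds in the whole range $g\geq 7$ of Mumford's theorem. The
second is to find the codimension at which subvarieties not of general
type first appear. The locus of products with an elliptic curve shows
that it is at most $g-1$. We solve the first problem, and we solve the
second for all $g\geq 9$.

A cotangent vector of $\HH_g$ is a symmetric $g\times g$ matrix, so it
has a rank. This rank governs the loss in the adjunction formula. Let
$\lambda$ be the Hodge class. If the conormal line of a divisor has
rank $r$ at a general point, then the conormal bundle is bounded above
by $\frac{2}{r}\lambda$. Without information on $r$, one therefore
needs modular forms of slope less than $g-1$. For $r=g$, slope less
than $g+1-\frac2g$ is enough, and such a form is known for $g=7$. There
is no local obstruction to small rank. We show that there is a global
one for the following class of subvarieties.

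\begin{definition}
A point of $\sA_g$ is \emph{Hodge generic} if the Mumford--Tate group of
the corresponding abelian variety is $GSp_{2g}$. A subvariety is
\emph{Hodge generic} if it contains such a point, that is, if it lies
in no proper special subvariety.
\end{definition}

All subvarieties in this paper are closed and irreducible. A singular
or open variety is said to be of general type if its smooth projective
models are.

The argument has three steps. In \S2 we prove that a general conormal
space of a Hodge generic subvariety meets every rank stratum in at most
the expected dimension. We use the Ax--Schanuel theorem of N. Mok,
J. Pila and J. Tsimerman \cite{MPT}, in a way close to its use for the
Betti map by Y. Andr\'e, P. Corvaja and U. Zannier \cite{ACZ}. In \S3
we state the main result (Theorem \ref{main}), deduce birational
rigidity (Corollary \ref{bir}), and turn the rank bound into a
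numerical criterion for general type. The criterion allows the modular
form to vanish on the subvariety. In \S4 we bound the multiplicity of
Mumford's modular form along the subvariety and check the criterion
genus by genus.

For $2\leq g\leq 5$ the space $\sA_g$ is unirational, and so contains
unirational divisors. We do not treat $g=6$. For $g=7$ and $g=8$ we
reach codimension $1$ and $3$ respectively, and we do not claim that
these two values are optimal.

\section{The Conormal Quadrics of a Hodge Generic Subvariety}

We assume $g\geq 3$ and put $N=g(g+1)/2$. The moduli space $\sA_g(8)$
with full level $8$ structure is smooth. It carries a universal abelian
variety with a universal theta divisor. If $E$ denotes the Hodge
bundle, then the Kodaira--Spencer map identifies the cotangent bundle
with $S^2E$. On $\HH_g$ this sends a symmetric matrix $\xi$ to the
covector $\tr(\xi\,d\tau)$. We refer to covectors as \emph{quadrics}.
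The \emph{corank} of a quadric is $g$ minus its rank.

The following well-known fact shows that subvarieties of codimension
at most $g-2$ are Hodge generic.

\begin{lemma}\label{special}
A proper special subvariety of $\sA_g$ has codimension at least $g-1$.
If equality holds, then the abelian varieties which it parametrizes
contain an elliptic curve.
\end{lemma}

\noindent\textbf{Proof:} Take a very general point $A$ of the special
subvariety, and let $V=H^1(A,\C)$ with its symplectic form $\psi$. Let
$\fh$ be the intersection of $\fsp(V)=S^2V$ with the complexified
Mumford--Tate Lie algebra. It is a proper reductive subalgebra, defined
over $\Q$, which acts semisimply on $V$ and contains the operator
defining the Hodge grading. The tangent space of the special subvariety
is $\fh^{-1,1}\subset S^2V^{0,1}$.

Suppose the codimension is at most $g-1$. Since $g-1$ quadrics in
$\PP^{g-1}$ have a common zero, $\fh$ contains a rank one operator
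$v^2=\psi(\cdot,v)v$. Let $V_1$ be an irreducible summand of $V$ on
which $v^2$ acts nontrivially. Then $v\in V_1$ and $\psi|_{V_1}\neq0$.
Hence $V_1$ is nondegenerate, and
$$
\fh\subset\fsp(V_1)\oplus\fsp(V_1^\perp).
$$
Suppose $V_1=V$. The rank one elements of $\fh$ span an ideal, under
which $V$ is isotypic. As this ideal contains an operator of rank one,
it acts irreducibly. An irreducible subalgebra of $\fsp(V)$ generated
by rank one operators is $\fsp(V)$ (\cite{De}, Lemme 5.11), which is a
contradiction.

Thus $\dim V_1=2p$ with $0<p<g$. Both summands are compatible with the
Hodge grading, so the codimension is at least $p(g-p)\geq g-1$. In the
case of equality, $\fh$ contains the whole $(-1,1)$ part of the direct
sum. By Hodge symmetry it contains the whole $(1,-1)$ part as well.
Hence $\fh=\fsp_2\oplus\fsp_{2g-2}$. The unique two-dimensional
submodule of $V$ is defined over $\Q$, and gives the elliptic curve.
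\proofend

We need the following case of \cite{MPT}, Theorem 1.1.

\begin{theorem}[Mok--Pila--Tsimerman]\label{AS}
Let $Z\subset\sA_g(8)$ be a subvariety of codimension $c$, with
preimage $\widetilde Z\subset\HH_g$. Let $W$ be an affine subspace of
the space of symmetric matrices. Let $U$ be an irreducible component of
$W\cap\widetilde Z$ which has positive dimension and contains a Hodge
generic point. Then $\dim U\leq\dim W-c$.
\end{theorem}

Indeed, by the cited theorem a component of larger dimension maps into
a proper weakly special subvariety. Since $PSp_{2g}$ is simple, a
proper weakly special subvariety through a Hodge generic point is a
point.

\begin{proposition}\label{rank}
Let $Z\subset\sA_g(8)$ be a Hodge generic subvariety of codimension
$c$, and let $\sK_s\subset S^2E_s$ be its conormal space at a general
point $s$. Let $0\neq\Gamma\subset\sK_s$ be an irreducible closed cone
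consisting of quadrics of corank at least $q$. Then
\begin{equation}\label{rankbound}
\dim\Gamma+\binom{q+1}{2}\leq c.
\end{equation}
\end{proposition}

\noindent\textbf{Proof:} Fix $0\leq q<g$ and put $r=g-q$. In the total
space of the conormal bundle of the smooth locus of $Z$, consider the
locus of quadrics of rank exactly $r$. Let $\Sigma$ be an irreducible
component of this locus which dominates $Z$. By the theorem on the
dimension of fibers, it suffices to prove
$$
\dim\Sigma\leq N-\binom{q+1}{2}.
$$
We lift the smooth locus of $\Sigma$ to $\HH_g$. Let $\widetilde\Sigma$
be the manifold of pairs $(\tau,P)$, where $P$ is a $g\times r$ matrix
and $(\tau,PP^t)$ lies in this lift. It is a principal
$O_r(\C)$-bundle, so its dimension is $\dim\Sigma+\binom r2$. Define
$$
\Phi:\widetilde\Sigma\to M_{g,r}(\C)\times M_{g,r}(\C),\qquad
\Phi(\tau,P)=(P,\tau P).
$$
On the target, with coordinates $(P,R)$, the differential of
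$\eta=\tr(P^tdR-R^tdP)$ is a symplectic form. Since $\tau$ is symmetric
and $PP^t$ is conormal to $Z$, we have
$$
\Phi^*\eta=\tr(PP^t\,d\tau)=0.
$$
The image of $d\Phi$ is therefore isotropic, and $\Phi$ has rank at
most $gr$.

Because $\Sigma$ dominates $Z$, we can choose $(\tau,P)$ with $\tau$
Hodge generic, such that $\Phi$ has constant rank near $(\tau,P)$. The
fiber of $\Phi$ through this point embeds into $W\cap\widetilde Z$,
where
$$
W=\{\tau' \mid \tau'P=\tau P\},\qquad \dim W=\binom{q+1}{2}.
$$
By Theorem \ref{AS}, the local dimension of the fiber is at most
$\max\{0,\binom{q+1}2-c\}$. Since $gr-\binom r2=N-\binom{q+1}2$, we
obtain
$$
\dim\Sigma\leq\max\Big\{N-\binom{q+1}{2},\ N-c\Big\}.
$$
The group $\C^*$ acts freely on the fibers of $\Sigma\to Z$, so
$\dim\Sigma>N-c$. The desired inequality follows.
\proofend

\begin{example}
For $c=1$ the proposition says that the conormal line of any divisor
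has rank $g$ at a general point. Thus, for $g\geq3$, every Siegel
modular form with reduced divisor satisfies the condition $(\star)$
which is taken as a hypothesis in \cite{GIMS}. For the Jacobian locus
with $g\geq4$ and $q=g-4$, the proposition gives $\dim\Gamma\leq g-3$.
This is attained by the tangent cones at the double points of the theta
divisor.
\end{example}

The classical argument of A. Andreotti and A. Mayer \cite{AM} converts
Proposition \ref{rank} into information on theta divisors, which we
shall use in \S4. The inequality in (ii) below agrees with the bound
conjectured by C. Ciliberto and G. van der Geer \cite{CG}.

\begin{lemma}\label{theta}
Let $Z\subset\sA_g(8)$ be Hodge generic of codimension $c\leq g-1$, and
let $(A,\Theta)$ be a general point of $Z$. Suppose that
$k=\dim\Sing\Theta\geq0$. Then:
\begin{itemize}
\item[(i)] all singular points of $\Theta$ have multiplicity two;
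\item[(ii)] $\binom{k+2}{2}\leq c$;
\item[(iii)] if $c\leq7$, then the Hessian of the theta function has
corank at least $3$ at only finitely many points of $\Sing\Theta$.
\end{itemize}
\end{lemma}

\noindent\textbf{Proof:} Let $s\in Z$ be the given point. We stratify
the universal theta divisor over $Z$ by the multiplicity in the fibers.
By generic smoothness, each point $x\in\Theta$ of multiplicity
$\mu\geq2$ lies on a local holomorphic section over $Z$ along which the
multiplicity is $\mu$. Let $\partial^I\theta$ be a derivative of
$\theta(\tau,z)$ of order $\mu-2$ in the variables $z$. Both
$\partial^I\theta$ and its $z$-gradient vanish along the section. We
differentiate along the section and use the heat equation
$$
4\pi\sqrt{-1}\;d_\tau\theta
=\sum_{i,j}\partial_i\partial_j\theta\;d\tau_{ij}.
$$
This shows that all derivatives of order $\mu-2$ of the leading form of
$\theta$ at $x$ belong to $\sK_s$.

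If $\mu\geq3$, then some derivative of order $\mu-3$ of the leading
form is a nonzero cubic. Let $p$ be the dimension of the span of its
first derivatives. The cubic depends on only $p$ linear forms, so this
span consists of quadrics of corank at least $g-p$. By
\eqref{rankbound},
$$
c\geq p+\binom{g-p+1}{2}\geq g,
$$
contrary to the hypothesis. This proves (i).

The second derivatives of $\theta$ restrict on $\Sing\Theta$ to
sections of the ample bundle $\sO(\Theta)$. By (i) they have no common
zero. So the Hessian defines a finite morphism
$\Sing\Theta\to\PP(\sK_s)$. At a smooth point of a $k$-dimensional
component, the tangent space lies in the kernel of the Hessian. The
cone over the image of this component thus has dimension $k+1$ and
consists of quadrics of corank at least $k$. Now \eqref{rankbound}
gives (ii). If $c\leq7$, then \eqref{rankbound} shows that
$\PP(\sK_s)$ contains only finitely many points of corank at least $3$.
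This gives (iii).
\proofend

\section{The Slope Criterion and The Main Result}

We put
$$
c(7)=1,\qquad c(8)=3,\qquad c(g)=g-2\ \textrm{ for } g\geq9.
$$

\begin{theorem}\label{main}
Let $g\geq7$. Every subvariety of $\sA_g$ of codimension at most $c(g)$
is of general type. If $g\geq10$, then a subvariety of codimension
$g-1$ which is not of general type is a special subvariety, and the
abelian varieties which it parametrizes contain an elliptic curve.
\end{theorem}

\begin{example}
The image of $\sA_1\times\sA_{g-1}$ in $\sA_g$ is uniruled and has
codimension $g-1$. So the bound $c(g)$ is optimal for all $g\geq9$.
\end{example}

The link between divisors and birational rigidity is due to Freitag
\cite{F2}. In our range it gives the following.

\begin{corollary}\label{bir}
Let $g\geq7$, and let $\Gamma_1,\Gamma_2\subset PSp_{2g}(\Z)$ be
subgroups of finite index. Every birational map
$\Gamma_1\backslash\HH_g\dashrightarrow\Gamma_2\backslash\HH_g$ is
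induced by an element of $PSp_{2g}(\R)$ which conjugates $\Gamma_1$ to
$\Gamma_2$. In particular, $\sA_g$ has no nontrivial birational
automorphism.
\end{corollary}

\noindent\textbf{Proof:} A prime divisor of $\Gamma_i\backslash\HH_g$
is finite over a divisor of $\sA_g$, so it is of general type.
Conversely, take a divisorial valuation of the function field whose
residue field is of general type. Extend it to the function field of a
neat finite cover, and consider its center on a smooth projective
toroidal compactification. The center is a divisor, because
exceptional divisors over a smooth variety are ruled. It is not a
boundary divisor, because those are covered by rational curves or by
abelian varieties of positive dimension. Thus the prime divisors of
$\Gamma_i\backslash\HH_g$ are determined by the function field, and the
given map is an isomorphism in codimension one.

By Lemma \ref{special}, the branch locus of
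$\HH_g\to\Gamma_i\backslash\HH_g$ has codimension at least two. The
complement in $\HH_g$ of a closed analytic set of codimension at least
two is simply connected. Hence the map lifts to a biholomorphism
between two such complements. Since $\HH_g$ is isomorphic to a bounded
convex domain, the lift and its inverse extend to $\HH_g$. This gives
the required element of $PSp_{2g}(\R)$. Finally, an element of
$Sp_{2g}(\R)$ which normalizes $Sp_{2g}(\Z)$ normalizes its additive
span $M_{2g}(\Z)$. It is therefore a real multiple of an element of
$GL_{2g}(\Z)$, and so lies in $Sp_{2g}(\Z)$.
\proofend

We now formulate the criterion from which Theorem \ref{main} will
follow. Write $\ee(x)=\exp(2\pi\sqrt{-1}\,x)$. The \emph{order} of a
nonzero Siegel modular form $F=\sum_T f(T)\,\ee(\tr T\tau)$ for
$Sp_{2g}(\Z)$ is
$$
b=\min\{v^tTv \mid f(T)\neq0,\ 0\neq v\in\Z^g\}.
$$
This is its vanishing order along the boundary of the partial
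compactification of $\sA_g$. The \emph{multiplicity} of $F$ along a
subvariety $Z$ is its vanishing order at a general point of the
preimage of $Z$ in $\HH_g$.

\begin{definition}
For $0\leq j<g$, let $q(j)$ be the largest integer $q$ with
$\binom{q+1}2\leq j$. We put
$$
\rho_j=\frac{2}{g-q(j)},\qquad
\epsilon_c=\rho_0+\rho_1+\cdots+\rho_{c-1}.
$$
\end{definition}

\begin{proposition}\label{criterion}
Let $g\geq7$, and let $Z\subset\sA_g$ be Hodge generic of codimension
$c$, with $1\leq c\leq g-1$. Let $F$ be a modular form of weight $a$
and order $b>0$, with multiplicity $m\geq0$ along $Z$. If
\begin{equation}\label{numerical}
2\epsilon_c\leq g-5\qquad\textrm{and}\qquad
\frac{a+m\rho_{c-1}}{b}<g+1-\epsilon_c,
\end{equation}
then $Z$ is of general type.
\end{proposition}

The proof needs two lemmas. Let $Y$ be a smooth projective variety. A
numerical curve class $\alpha$ on $Y$ is \emph{movable} if it is
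nonnegative on all effective divisors. We take degrees and slopes of
torsion free sheaves with respect to $\alpha$, and all tensor
operations are understood in the reflexive sense. By \cite{GKP},
\S2 and \S4, Harder--Narasimhan filtrations exist, and the tensor
product of semistable sheaves is semistable. Consequently $\mu_{\min}$
and $\mu_{\max}$ are additive on tensor products.

\begin{lemma}\label{slope}
Let $\sE$ be a reflexive sheaf of rank $g$ on $Y$ with
$\mu_{\min}(\sE)\geq0$. Let $\sK\subset S^2\sE$ be a subsheaf of rank
$c$, with $1\leq c\leq g-1$, whose general fiber satisfies
\eqref{rankbound}. Then
$$
\mu_{\max}(\sK)\leq\rho_{c-1}\deg\sE,\qquad
\deg\sK\leq\epsilon_c\deg\sE.
$$
\end{lemma}

\noindent\textbf{Proof:} Let $\mu_0\leq\cdots\leq\mu_{c-1}$ be the
Harder--Narasimhan slopes of $\sK$, repeated according to the ranks. It
suffices to show that $\mu_j\leq\rho_j\deg\sE$.

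There is a step $\sM$ of the filtration with $\mu_{\min}(\sM)=\mu_j$
and rank at least $c-j$. Let $r$ be the rank of a general quadric in a
general fiber of $\sM$. By \eqref{rankbound} we have $r\geq g-q(j)$.
The $r\times r$ minors define a nonzero map
$$
S^r\sM\to\textstyle\bigwedge^r\sE\otimes\bigwedge^r\sE.
$$
Since $\bigwedge^r\sE=(\bigwedge^{g-r}\sE)^*\otimes\det\sE$ and
$\mu_{\min}(\sE)\geq0$, we have
$\mu_{\max}(\bigwedge^r\sE)\leq\deg\sE$. Therefore
$r\mu_j\leq2\deg\sE$, as required.
\proofend

The second lemma deals with the singularities of $\sA_g$. It
strengthens the inequality $\sum_{i\leq j}\{a_i+a_j\}\geq1$ of Tai
\cite{Ta}. Here $\{x\}\in[0,1)$ is the fractional part of $x$. We
write $\|x\|$ for the distance from $x$ to $\Z$.

\begin{lemma}\label{age}
Let $g\geq7$ and $0\leq2\epsilon\leq g-5$. Let $a_1,\ldots,a_g\in\Q$ be
such that the $2g$ numbers $\ee(\pm a_j)$ are the eigenvalues of an
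integral matrix. Assume that these numbers are not all $1$ and not all
$-1$. Then there are $w_1,\ldots,w_g\geq0$, in the additive group
generated by $\frac1{12}$ and the $a_j$, such that
$$
\sum_{i\leq j}u_{ij}-\epsilon\sum_jw_j\geq1,\qquad\textrm{where}\quad
u_{ij}=\min\big(w_i+w_j,\ \{a_i+a_j\}\big).
$$
\end{lemma}

\noindent\textbf{Proof:} Denote the left hand side by $\Delta$. Suppose
first that two of the $a_j$, say $a_1$ and $a_2$, satisfy
$\|a_1-a_2\|\geq\frac14$. Then $\{a_1+a_j\}+\{a_2+a_j\}\geq\frac14$ for
all $j$. Take $w_1=w_2=\frac14$ and $w_j=0$ for $j\geq3$. We get
$u_{11}+u_{12}\geq\frac14$, and $u_{1j}+u_{2j}\geq\frac14$ for
$j\geq3$. Hence $\Delta\geq(g-1-2\epsilon)/4\geq1$.

Otherwise the $a_j$ lie modulo $\Z$ in an interval of length less than
$\frac14$. We may add $\frac12$ to all of them, since this replaces the
matrix by its negative and does not change $\{a_i+a_j\}$. So we may
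assume
$$
a_1\leq\cdots\leq a_g<a_1+\tfrac14,\qquad 0\leq a_g<\tfrac12.
$$
The set of eigenvalues is stable under Galois conjugation. A root of
unity of order $n\neq1,6$ has a conjugate $\ee(h/n)$ with
$\|h/n\|\geq\frac14$. This is clear for $n=2$. For the other $n$, take
$h=\frac{n-1}2$, $\frac n2-1$ or $\frac n2-2$, according as $n$ is odd,
divisible by $4$, or twice an odd number.

If $a_1\geq0$, it follows that $a_g\geq\frac16$. Take $w_j=a_j$. Then
$u_{ij}=a_i+a_j$, and
$$
\Delta=(g+1-\epsilon)\sum_ja_j\geq\frac{g+1-\epsilon}{6}\geq1.
$$
If $a_1<0$, then all $|a_j|<\frac14$, so all eigenvalues have order $1$
or $6$. This forces $a_1=-\frac16$ and $a_j\in\{-\frac16,0\}$ for all
$j$. Take $w_1=\frac23$ and $w_j=0$ for $j\geq2$. Then
$u_{1j}\geq\frac23$ for all $j$, and
$\Delta\geq\frac23(g-\epsilon)\geq1$.
\proofend

\noindent\textbf{Proof of Proposition \ref{criterion}:} Let $X^\circ$
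be a smooth dense open subset of $Z$ over which the automorphism groups
are $\{\pm1\}$. Let $X$ be a smooth projective compactification of
$X^\circ$. We must show that $K_X$ is big. Let $Z'$ be a component of
the preimage of $X^\circ$ in $\sA_g(8)$. It is a Galois \'etale cover
of $X^\circ$.

A small loop around a general point of a prime divisor $B\subset X$
determines an element $\gamma_B\in Sp_{2g}(\Z)$, up to sign and
conjugacy. It is quasi-unipotent by the monodromy theorem. We say that
$B$ is
\begin{itemize}
\item of the first kind if $\gamma_B=\pm1$;
\item of the second kind if $\gamma_B\neq\pm1$ and one of
$\pm\gamma_B$ is unipotent;
\item of the third kind otherwise.
\end{itemize}
The divisors of the second and third kinds lie in $X\setminus X^\circ$.

We choose a generically finite surjective morphism $f:Y\to X$, with $Y$
smooth and projective, having the following properties. The extension
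$\C(Y)/\C(X)$ is Galois and contains $\C(Z')$. The complement of
$f^{-1}(X^\circ)$ is a simple normal crossing divisor. The ramification
index over each $B$ of the third kind is divisible by $12$ times the
order of the semisimple part of $\gamma_B$.

Over $f^{-1}(X^\circ)$ we have an abelian scheme with level $8$
structure, so its local monodromies are unipotent. Let $E$ be the
canonical extension of its Hodge bundle to $Y$. It is nef by the
Fujita--Kawamata theorem \cite{Ka}. The class $\lambda=c_1(E)$ is big,
since it is the pull-back of an ample class under the generically
finite map from $Y$ onto its image in the Satake compactification. The
Kodaira--Spencer map $\kappa$ sends $S^2E$ to the logarithmic cotangent
bundle of $Y$, and is generically surjective. Its kernel $\sK$ is
generically the pull-back of the conormal bundle of $Z'$. By
Proposition \ref{rank}, the general fiber of $\sK$ satisfies
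\eqref{rankbound}.

Fix a movable class $\beta$ on $X$, and define a movable class $\alpha$
on $Y$ by $\alpha\cdot H=\beta\cdot f_*H$. All degrees below are taken
with respect to $\alpha$. Divisors contracted by $f$ have degree zero.
Hence only the prime divisors $B'\subset Y$ which dominate a divisor
$B\subset X$ contribute to degrees. Let $D$ and $R$ be the pull-backs
to $Y$ of the sums of the divisors of the second and of the third kind,
respectively.

\medskip
\noindent Claim 1: We have
$\deg f^*K_X\geq(g+1-\epsilon_c)\deg E-\deg D$.

\medskip
\noindent Proof of Claim 1: Suppose $B$ is of the first kind. The
period map is then holomorphic at a general point of $B$, by the
Riemann extension theorem. So $\kappa$ takes values in $f^*\Omega_X$ at
the generic point of $B'$. For the other two kinds, it takes values in
$\Omega_Y(\log B')=f^*\Omega_X(\log B)$.

Let $B$ be of the third kind, and let $e$ be the ramification index of
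$B'$. Choose a generator $\sigma$ of the inertia group and a
uniformizer $t$ of $\sO_{Y,B'}$ with $\sigma t=\ee(1/e)t$. The element
$\sigma$ acts on $Z'$ by a change of level structure. It therefore
lifts to a semilinear automorphism of finite order of the generic
abelian variety, and hence of the stalk $E_{B'}$. This stalk has a
basis of eigenvectors,
$$
\sigma\omega_j=\ee(a_j)\,\omega_j,\qquad 1\leq j\leq g.
$$
The canonical extension of the first de Rham cohomology is an extension
of $E^*$ by $E$. On its fiber along $B'$, the element $\sigma$ acts as
the semisimple part of $\pm\gamma_B^{\pm1}$. So the $a_j$ satisfy the
hypotheses of Lemma \ref{age}. Let $w_j$ and $u_{ij}$ be given by that
lemma with $\epsilon=\epsilon_c$. The numbers $ew_j$ and $eu_{ij}$ are
integers.

We enlarge $E$ and $S^2E$ along all these divisors $B'$. Let $E'$ and
$\sG$ be the reflexive sheaves whose stalks at such a $B'$ have the
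bases
$$
t^{-ew_j}\omega_j\qquad\textrm{and}\qquad
t^{-eu_{ij}}\omega_i\omega_j\quad(i\leq j),
$$
and which agree with $E$ and $S^2E$ at the other points of codimension
one. Since $u_{ij}\leq w_i+w_j$, we have $\sG\subset S^2E'$. Since $E$
is nef and $E\subset E'$ has full rank, we have
$\mu_{\min}(E')\geq0$. From $c_1(S^2E)=(g+1)\lambda$ and Lemma
\ref{age} we get
\begin{equation}\label{gain}
\deg\sG-\epsilon_c\deg E'\geq(g+1-\epsilon_c)\deg E+\deg R.
\end{equation}

The map $\kappa$ commutes with $\sigma$, and $f^*\Omega_X(\log B)$ has
a $\sigma$-invariant basis. The coefficients of
$\kappa(\omega_i\omega_j)$ in this basis are regular, and they are
eigenfunctions with eigenvalue $\ee(a_i+a_j)$. They therefore vanish to
order at least $e\{a_i+a_j\}\geq eu_{ij}$. Thus $\kappa$ still maps
$\sG$ into $f^*\Omega_X(\log B)$ at $B'$.

Let $\sK'$ be the saturation of $\sK$ in $\sG$. We take the determinant
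of the map induced by $\kappa$ on $\sG/\sK'$, and then apply Lemma
\ref{slope} to $\sK'\subset S^2E'$. This gives
$$
\deg(f^*K_X+D+R)\geq\deg\sG-\deg\sK'\geq\deg\sG-\epsilon_c\deg E'.
$$
Together with \eqref{gain}, this proves Claim 1.

\medskip
\noindent Claim 2: We have $b\deg D\leq(a+m\rho_{c-1})\deg E$.

\medskip
\noindent Proof of Claim 2: The leading term of $F$ along $Z'$ is a
nonzero rational section $\phi$ of
$$
(\det E)^{a}\otimes S^m\sK\ \subset\ (\det E)^{a}\otimes S^m(S^2E).
$$
The inclusion is that of a subbundle in codimension one. In the frame
$dz_1,\ldots,dz_g$ of $E$, the coefficients of $\phi$ are constant
multiples of the partial derivatives of $F$ of order $m$.

We compute the order of $\phi$ along $B'$ on a general transversal disc
with coordinate $t$. By the nilpotent orbit theorem \cite{Sch}, after a
change of integral symplectic basis the period matrix is
$$
\tau(t)=\frac{\log t}{2\pi\sqrt{-1}}\,M+\tau_0(t).
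$$
Here $M$ is an integral positive semidefinite matrix, $\tau_0$ is
holomorphic at $0$, and $\operatorname{Im}\tau_0(0)$ is positive
definite on $\ker M$. Moreover, the $dz_j$ form a frame of $E$ at
$t=0$. Fix a small $t_0>0$. For $t$ near $0$, the matrix
$\tau_1(t)=\frac{\log t_0}{2\pi\sqrt{-1}}M+\tau_0(t)$ stays in a
compact subset of $\HH_g$. Each derivative of $F$, evaluated at
$\tau(t)$, has the form
$$
\sum_Tf'(T)\,\ee(\tr T\tau_1(t))\,(t/t_0)^{\tr TM},
$$
where only Fourier indices $T$ of $F$ occur. Fourier series converge
absolutely and locally uniformly on $\HH_g$. Hence
$\ord_{B'}\phi\geq\min_T\tr TM\geq0$.

If $B$ is of the second kind and $e$ is the ramification index of $B'$,
then $M=eM_0$ with $M_0$ integral and nonzero. We have $\tr TM_0\geq b$
by an inequality of Barnes and Cohn \cite{BC}. To see it, use
$GL_g(\Z)$ to bring $M_0$ to a positive definite $r\times r$ block
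$M_1$ bordered by zeros, and let $T_1$ be the corresponding block of
$T$. The inequality of arithmetic and geometric means and Minkowski's
theorem give
$$
\tr TM_0\geq r(\det T_1\det M_1)^{1/r}\geq r(\det T_1)^{1/r}
\geq\min_{0\neq v\in\Z^r}v^tT_1v\geq b.
$$
So $\ord_{B'}\phi\geq eb$ in this case.

It follows that $\phi$ generates a rank one subsheaf of $S^m\sK$ whose
saturation has degree at least $b\deg D-a\deg E$. By Lemma \ref{slope},
this degree is at most $m\mu_{\max}(\sK)\leq m\rho_{c-1}\deg E$. This
proves Claim 2.

\medskip
Let $\delta>0$ be the difference of the two sides of the second
inequality in \eqref{numerical}. The two claims give
$\deg f^*K_X\geq\delta\deg E$, that is,
$$
\big((\deg f)K_X-\delta f_*\lambda\big)\cdot\beta\geq0.
$$
This holds for every movable class $\beta$, so the class in parentheses
is pseudo-effective. Since $f_*\lambda$ is big, $K_X$ is big.
\proofend

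\section{Multiplicity of the Andreotti--Mayer Divisor and Verification
of the Criterion}

For $g\geq4$, the locus $N_0\subset\sA_g$ where the theta divisor is
singular is the union of two irreducible divisors, $\theta_{\rm null}$
and $N_0'$. At a general point of $\theta_{\rm null}$ the singular
locus is one ordinary double point. At a general point of $N_0'$ it
consists of two ordinary double points. The reduced divisor $N_0'$ is
cut out by a modular form $F_g$ of weight and order
$$
a_g=\frac{(g+3)\,g!}{4}-2^{g-3}(2^g+1),\qquad
b_g=\frac{(g+1)!}{24}-2^{2g-6}.
$$
These results are due to Mumford \cite{Mu} and O. Debarre \cite{Db}; see
also \cite{GIMS}, \S3.3. We shall apply Proposition \ref{criterion} to
$F_g$, so we need an upper bound for its multiplicity.

\subsection{The multiplicity bound}
The proof below adapts a formula of P. Aluffi and F. Cukierman
\cite{AC} for the multiplicity of the discriminant of a linear system.

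\begin{proposition}\label{mult}
Let $g\geq4$, and let $(A,\Theta)$ be a principally polarized abelian
variety. Assume that $k=\dim\Sing\Theta\geq0$ and that all singular
points of $\Theta$ have multiplicity two. Let $m$ be the vanishing
order of $F_g$ at a period matrix of $(A,\Theta)$. Then
$$
m\leq\tfrac12(k+1)\,g!.
$$
If $k=2$ and the Hessian has corank at least $3$ at only finitely many
points of $\Sing\Theta$, then $m\leq g!$.
\end{proposition}

\noindent\textbf{Proof:} Let $p:\sX\to\sA_g(8)$ be the universal
family. The relative first jet of the theta function is a section of a
vector bundle $\sP$ of rank $g+1$ on $\sX$. We have
$c(\sP|_A)=(1+\Theta)^{g+1}$. The localized top Chern class of this
section (\cite{Fu}, \S14.1) pushes forward to a Weil divisor supported
on the preimage of $N_0$. Its coefficients, computed at general points,
are $1$ over $\theta_{\rm null}$ and $2$ over $N_0'$.

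Let $C\subset\sA_g(8)$ be a smooth locally closed curve through the
given point, with local parameter $t$ and tangent vector $u=(u_{ij})$.
Let $I$ be the ideal of the zero scheme of the section on
$\sX_C=p^{-1}(C)$. Let $J\subset A$ be its zero scheme on the central
fiber. The ideal of $J$ in $\sX_C$ is $I+(t)$.

\medskip
\noindent Claim: For a suitable $u$, the function $t$ is integral over
$I$ at all points of $A$.

\medskip
\noindent Proof of Claim: Over $C$ write $\theta=\varphi(z)+th(t,z)$.
By the heat equation, $h_0=h(0,\cdot)$ is a nonzero constant times
$\sum u_{ij}\partial_i\partial_j\varphi$. By Hironaka's theorem
\cite{Hi}, the singular locus of $\{\varphi=0\}\subset\C^g$ has a
locally finite stratification satisfying Thom's condition. This means
that every limit of scalar multiples of $d\varphi$, at points tending
to a point $x$ of a stratum, annihilates the tangent space of that
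stratum at $x$. The functions $\partial_i\partial_j\varphi$ have no
common zero on any stratum. By Sard's theorem we can choose $u$ so that
$0$ is a regular value of the restriction of $h_0$ to every stratum.

Suppose $t$ is not integral over $I$ at a point $x$, which is
necessarily singular on $\Theta$. By the valuative criterion there is a
holomorphic arc $(t(s),z(s))$ through $(0,x)$ along which
$\ord t<\ord I$. As $s\to0$, we thus have
$$
\varphi/t+h\to0,\qquad d_z\varphi/t+d_zh\to0.
$$
The second relation gives $\ord d_z\varphi\geq\ord t$. Since
$\varphi(x)=0$, the chain rule gives $\ord\varphi>\ord d_z\varphi$. The
first relation now gives $h_0(x)=0$. Moreover
$dh_0(x)=-\lim d_z\varphi/t$ annihilates the tangent space of the
stratum through $x$. This contradicts the choice of $u$, and proves the
claim.

\medskip
By the claim, after shrinking $C$ the zero set of $I$ lies in $A$.
Furthermore, $I$ and $I+(t)$ have the same normalized blow-up with the
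same exceptional divisor, and hence the same Segre class. As $A$ has
trivial normal bundle in $\sX_C$, this class is $s(J,\sX_C)=s(J,A)$
(\cite{Fu}, Example 4.2.6). The local intersection number of $C$ with
the above Weil divisor is at least $2m$. It equals the degree of the
localized top Chern class on $\sX_C$. By \cite{Fu}, Propositions 6.1
and 14.1, we obtain
$$
2m\leq\int(1+\Theta)^{g+1}\cap s(J,A).
$$

Let $\widetilde A\to A$ be the normalized blow-up of $J$, with
exceptional divisor $G$. We keep the notation $\Theta$ for the
pull-back of $\Theta$, and put
$$
L=\Theta-G,\qquad d_i=L^i\cdot\Theta^{g-i}.
$$
The line bundle $\sO(L)$ is a quotient of the pull-back of
$\sP^*|_A\otimes\sO(\Theta)$, which is an extension of trivial bundles.
So $L$ is nef and $d_i\geq0$. From
$$
(1+\Theta)^{g+1}\frac{G}{1+G}
=(1+\Theta)^{g+1}-\sum_{i\geq0}L^i(1+\Theta)^{g-i}
$$
and $\Theta^g=g!$, we get
\begin{equation}\label{segre}
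2m\leq\sum_{i=0}^{g}(g!-d_i).
\end{equation}
The image of $G$ in $A$ has dimension $k$, so $d_i=g!$ for $i<g-k$.
The first assertion follows.

For the second assertion, let $S$ be the union of the two-dimensional
components of $\Sing\Theta$. Let $x\in S$ be a point where the Hessian
has corank at most $2$. By the splitting lemma, there are local
coordinates at $x$ in which
$$
\varphi=z_1^2+\cdots+z_{g-2}^2+\chi(z_{g-1},z_g).
$$
The singular locus has dimension two at $x$, so $\chi=0$. Thus, outside
a finite set, $S$ is smooth, $J$ coincides with $S$ near $S$, and the
Hessian is nondegenerate on the normal bundle $\sN$ of $S$.

Let $G_S$ be the union of the components of $G$ which dominate a
component of $S$. They have multiplicity one in $G$ and multiplicity
two in the pull-back of $\Theta$. So $\Theta-G-G_S$ is an effective
Weil divisor. As $L$ and $\Theta$ are nef,
$$
d_{g-1}\geq L^{g-2}\cdot\Theta\cdot G_S.
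$$
Let $\Gamma$ be the intersection of $S$ with a general member of
$|3\Theta|$. It is a smooth curve avoiding the finite set. On $\Gamma$
the Hessian gives $\sN\simeq\sN^*\otimes\sO(\Theta)$, so
$\deg\sN|_\Gamma=\frac{g-2}2\,\Theta\cdot\Gamma$. The part of $G_S$
over $\Gamma$ is the bundle of lines in $\sN|_\Gamma$. On it
$$
L^{g-2}=(g-2)\,\Theta\cdot\Gamma-\deg\sN|_\Gamma
=\tfrac{g-2}{2}\,\Theta\cdot\Gamma.
$$
Hence $d_{g-1}\geq\frac{g-2}2\,\Theta^2\cdot S\geq\Theta^2\cdot S$. On
the other hand,
$$
g!-d_{g-2}=\Theta^2\cdot G\cdot L^{g-3}=\Theta^2\cdot S.
$$
Therefore $d_{g-2}+d_{g-1}\geq g!$, and \eqref{segre} gives
$2m\leq2\,g!$.
\proofend

We now prove Theorem \ref{main}. Codimension zero is Mumford's theorem.
By Lemma \ref{special}, it suffices to show that a Hodge generic
subvariety $Z$ of codimension $c\geq1$ is of general type in the
following cases: $c\leq c(g)$ for $g=7,8,9$, and $c\leq g-1$ for
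$g\geq10$. Let $m$ be the multiplicity of $F_g$ along $Z$. Let $k$ be
the dimension of the singular locus of the theta divisor at a general
point of $Z$, with $k=-1$ and $m=0$ if it is empty. By Lemma
\ref{theta} and Proposition \ref{mult},
\begin{equation}\label{km}
\binom{k+2}{2}\leq c,\qquad m\leq\tfrac12(k+1)\,g!.
\end{equation}
It remains to check \eqref{numerical} for $F=F_g$.

\subsection{Genus $7$ to $10$}
For $g=7$ the subvariety $Z$ is a divisor. Since the divisor of $F_g$
is reduced, $m\leq1$. For $g=8$ we have $c\leq3$, so \eqref{km} gives
$k\leq1$ and $m\leq8!$. For $g=9$ we have $c\leq7$ and $k\leq2$. If
$k\leq1$, then $m\leq9!$ by \eqref{km}. If $k=2$, the same bound
follows from Lemma \ref{theta} (iii) and the second assertion of
Proposition \ref{mult}. For $g=10$ we have $c\leq9$, so $k\leq2$ and
$m\leq\frac32\cdot10!$.

The numbers $\rho_{c-1}$ and $\epsilon_c$ are nondecreasing in $c$. It
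is therefore enough to consider the largest value of $c$ in each genus.
The values are as follows.
$$
\renewcommand{\arraystretch}{1.35}
\begin{array}{c|cccc}
g&7&8&9&10\\ \hline
c&1&3&7&9\\
a_g&10536&102656&1055808&11662400\\
b_g&1424&14096&147104&1646816\\
\rho_{c-1}&2/7&2/7&1/3&2/7\\
\epsilon_c&2/7&23/28&241/126&2837/1260\\
m\rho_{c-1}&\leq2/7&\leq11520&\leq120960&\leq1555200\\ \hline
(a_g+m\rho_{c-1})/b_g&<7.40&<8.10&<8.00&<8.03\\
g+1-\epsilon_c&>7.71&>8.17&>8.08&>8.74
\end{array}
$$
In each column we also have $2\epsilon_c\leq g-5$. Thus
\eqref{numerical} holds.

\subsection{Genus at least $11$}
Here $c\leq g-1$. Every integer $n\geq0$ satisfies
$3n\leq3+\binom{n+1}2$. We apply this to $n=q(c-1)$ and to $n=k+1$,
and find
$$
3\,q(c-1)\leq g+1,\qquad 3(k+1)\leq g+2.
$$
It follows that
$$
\rho_{c-1}\leq\frac{6}{2g-1},\qquad
\epsilon_c\leq(g-1)\rho_{c-1}<3,\qquad
m\rho_{c-1}\leq\frac{g+2}{2g-1}\,g!<\frac34\,g!.
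$$
In particular $2\epsilon_c<6\leq g-5$. We also have
$a_g<\frac14(g+3)\,g!$ and $b_g>0.99\,(g+1)!/24$. Hence
$$
\frac{a_g+m\rho_{c-1}}{b_g}<\frac{6(g+6)}{0.99\,(g+1)}<9
<g+1-\epsilon_c.
$$
So \eqref{numerical} holds in every case, and Proposition
\ref{criterion} gives Theorem \ref{main}.
\proofend

\end{document}
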